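\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ind}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\Trel}{T_{\rm rel}}
\newcommand{\Tmix}{T_{\rm mix}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Polymer pinning dynamics in the localized phase]{Scaling limit, spectral gap and cutoff for polymer pinning dynamics in the localized phase}
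\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the heat-bath dynamics of a polymer of length $2L$ above a wall which rewards each contact by a factor $\gl$. Let $\gl\in(2,\infty)$, and let the initial profile be any $1$-Lipschitz function whose positivity set is an interval. We prove that, under diffusive scaling, the polymer converges to the unique solution of a free boundary problem: the heat equation with contact slope $1-2/\gl$. At the critical point $\gl=2$ the limit is the heat equation. Both statements were conjectured by Lacoin, who treated $\gl<2$ and $\gl=\infty$. The assumption on the positivity set cannot be dropped. For all $\gl\in(2,\infty)$ we also prove that the relaxation time is of order $L$, as conjectured by Caputo, Martinelli and Toninelli, and that there is cutoff at time $T_\gl L^2$, with $T_\gl$ explicit.
\end{abstract}

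\maketitle
\tableofcontents

\section{Introduction}

\subsection{Pinning dynamics out of equilibrium}

In the pinning model with a wall, a non-negative random walk bridge of length $2L$ receives a weight $\gl$ for each visit to zero. At equilibrium the path is localized along the wall exactly when $\gl>2$ (see \cite{Gia}).

The heat-bath dynamics of this model is much less well understood. Caputo, Martinelli and Toninelli \cite{CMT} proved that for all $\gl$ the relaxation time is $O(L^2)$ and the mixing time is $O(L^2\log L)$. For $\gl>2$ they obtained lower bounds of order $L$ and $L^2$ respectively, and conjectured that these are the true orders.

Lacoin \cite{Lac} identified the diffusive scaling limit in two cases. For $\gl<2$ it is the heat equation. For $\gl=\infty$, and smooth initial profiles which leave the wall with slope $\pm1$, it is a free boundary problem. He conjectured the form of the limit for $\gl\in[2,\infty)$. Later Yang \cite{Yang} proved cutoff for $\gl\le1$, and from extremal initial conditions for $\gl\in(1,2)$. He also observed that Lacoin's conjecture suggests a mixing time asymptotic to $C(\gl)L^2$ when $\gl>2$.

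To our knowledge, these questions were open for every fixed $\gl\in(2,\infty)$. We answer them in the whole of this range, and we obtain the scaling limit for every $\gl\in[0,\infty]$ with no smoothness assumption.

\subsection{A free boundary problem with prescribed contact slope}

For $\gl>2$ set $d_\gl:=1-2/\gl$. The conjecture of \cite[Section 2.7]{Lac} is that the limit profile $u$ vanishes outside a moving interval $(l(t),r(t))$ and satisfies, with $d=d_\gl$,
\begin{equation}\label{fbp}
\begin{cases}
u_t=u_{xx}\quad\text{in }(l(t),r(t)),\\
u(l(t),t)=u(r(t),t)=0,\\
u_x(l(t),t)=-u_x(r(t),t)=d.
\end{cases}
\end{equation}
For smooth solutions, differentiating the second line gives the laws of motion $l'=-u_{xx}/d$ and $r'=u_{xx}/d$ written in \cite{Lac}. As the initial slope may exceed $d$, the interval can expand. It can then reach the points $\pm1$ at which the polymer is clamped, and there the slope condition becomes an inequality.

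\section{Model and results}

\subsection{The dynamics}

Let $\Omega_L$ be the set of paths $\eta:\{-L,\dots,L\}\to\{0,1,2,\dots\}$ with $\eta_{\pm L}=0$ and $|\eta_{x+1}-\eta_x|=1$. Let $N(\eta)$ be the number of \emph{contacts}, that is, of sites $|x|<L$ with $\eta_x=0$. The equilibrium measure is
$$\pi(\eta)=\pi^\gl_L(\eta):=\gl^{N(\eta)}/Z_L.$$
If $\eta_{x-1}=\eta_{x+1}\ge1$, let $\eta^x$ be the path obtained by flipping the corner at $x$. This flip occurs at rate
$$
c_x(\eta):=\begin{cases}
2\gl/(1+\gl)&\text{if it creates a contact},\\
2/(1+\gl)&\text{if it removes a contact},\\
1&\text{otherwise}.
\end{cases}
$$
In all other cases we set $\eta^x=\eta$ and $c_x(\eta)=0$. These are the rates of \cite{Lac}, and they make sense for $\gl\in[0,\infty]$. With $\nabla_x\varphi(\eta):=\varphi(\eta^x)-\varphi(\eta)$, the generator and the Dirichlet form are
$$\cL\varphi:=\sum_xc_x\nabla_x\varphi,\qquad
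\cE(\varphi):=\sum_x\cE_x(\varphi),\qquad \cE_x(\varphi):=\tfrac12\pi\big(c_x(\nabla_x\varphi)^2\big).$$
For $\gl\in(0,\infty)$ the chain $(\eta(t))_{t\ge0}$ is reversible for $\pi$. Its relaxation time is $\Trel(\gl,L):=\sup_\varphi\Var_\pi(\varphi)/\cE(\varphi)$, with $\Trel(\gl,1):=0$. We write $\Tmix(\gep)$ for the first time at which the total variation distance to $\pi$ is at most $\gep$ for every initial condition.

Paths are extended by linear interpolation, and we set
$$u_L(x,t):=L^{-1}\eta_{Lx}(L^2t),\qquad x\in[-1,1],\ t\ge0.$$
Then $u_L(\cdot,t)$ belongs to the set $\cF$ of non-negative $1$-Lipschitz functions on $[-1,1]$ which vanish at $\pm1$. We call $f\in\cF$ a \emph{droplet}, and write $f\in\cD$, if $\{f>0\}$ is an interval (possibly empty). The dynamics \emph{starts from} $f_0$ if $u_L(\cdot,0)\to f_0$ uniformly.

\subsection{Solving the free boundary problem}

\begin{definition}\label{def}
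Let $d\in[0,1]$. A continuous function $u$ on $[-1,1]\times[0,\infty)$ is a \emph{solution with slope $d$} if the following holds.
\begin{itemize}
\item[(i)] $u(\cdot,t)\in\cD$ for all $t$, and the weak derivative $u_t$ is square integrable on $[-1,1]\times[t_1,t_2]$ whenever $0<t_1<t_2$.
\item[(ii)] $u_t=u_{xx}$ in $\{u>0\}\cap\{t>0\}$.
\item[(iii)] For almost every $t$ such that $(l,r):=\{u(\cdot,t)>0\}$ is not empty,
\begin{align*}
u_x(l+,t)&\ge d,\quad\text{with equality if }l>-1,\\
-u_x(r-,t)&\ge d,\quad\text{with equality if }r<1.
\end{align*}
\end{itemize}
Solutions on a bounded time interval are defined in the same way.
\end{definition}

By (i) and (ii), $u(\cdot,t)\in H^2(l,r)$ for almost every $t$, so the limits in (iii) exist. A classical solution of \eqref{fbp} with values in $\cD$ is a solution in this sense. So is the solution of the heat equation with Dirichlet condition at $\pm1$, with $d=0$.

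\begin{theorem}\label{th:pde}
For every $d\in(0,1)$ and $f_0\in\cD$ there is a unique solution $u^d$ with slope $d$ and $u^d(\cdot,0)=f_0$. It is non-increasing in $d$. There is a time $\tau_d(f_0)\le\frac1{2d}\int f_0$ such that $u^d(\cdot,t)\equiv0$ if and only if $t\ge\tau_d(f_0)$.
\end{theorem}

Uniqueness also holds on bounded time intervals. Hence $u^d$ agrees with the classical solution of \eqref{fbp} for as long as the latter exists. We do not study the regularity of $l$ and $r$.

\subsection{The scaling limit}

\begin{theorem}\label{th:main}
Let the dynamics start from $f_0\in\cF$. In each of the following cases, for every $T>0$,
$$\lim_{L\to\infty}\ \sup_{x\in[-1,1],\,t\le T}|u_L(x,t)-u(x,t)|=0\quad\text{in probability}.$$
\begin{itemize}
\item[(i)] $\gl\in(2,\infty)$, $f_0\in\cD$, and $u=u^{d_\gl}$.
\item[(ii)] $\gl\in[0,2]$, and $u$ solves the heat equation with initial datum $f_0$ and $u(\pm1,t)=0$.
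\item[(iii)] $\gl=\infty$, $f_0\in\cD$, and $u=u^1:=\lim_{d\uparrow1}u^d$.
\end{itemize}
\end{theorem}

Case (i), and case (ii) for $\gl=2$, are the conjectures of \cite{Lac}. Case (iii) removes the smoothness and slope assumptions from the convergence result of \cite{Lac}. By Lemma \ref{comp} below, $u^1$ is the classical solution when there is one.

\subsection{Relaxation to equilibrium for $\gl\in(2,\infty)$}

\begin{theorem}\label{th:gap}
For every $[a,b]\subset(2,\infty)$ there is $C$ such that $\Trel(\gl,L)\le CL$ for all $L$ and all $\gl\in[a,b]$.
\end{theorem}

Together with the lower bound of \cite{CMT}, this shows that the spectral gap is of order $1/L$. Next, the polymer reaches equilibrium exactly when the droplet disappears. Set
$$A(t):=\frac{32}{\pi^3}\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^3}e^{-(2k+1)^2\pi^2t/4},\qquad
T_\gl:=\min_{t\ge0}\Big(t+\frac{A(t)}{2d_\gl}\Big).$$

\begin{theorem}\label{th:cutoff}
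Let $\gl\in(2,\infty)$. If the dynamics starts from $f_0\in\cD$, the total variation distance between the law of $\eta(L^2t)$ and $\pi$ tends to $1$ for $t<\tau_{d_\gl}(f_0)$, and to $0$ for $t>\tau_{d_\gl}(f_0)$. Moreover, for every $\gep\in(0,1)$,
$$\lim_{L\to\infty}\Tmix(\gep)/L^2=T_\gl.$$
\end{theorem}

\subsection{Discussion on the case of several droplets}

One would like Theorem \ref{th:main}(i) to hold for all $f_0\in\cF$. This is false: when two droplets are separated by a flat stretch, $f_0$ does not determine the evolution. We write w.h.p.\ for ``with probability tending to one''.

\begin{proposition}\label{several}
Let $\gl\in(2,\infty)$. Suppose that $f_0\in\cF$ vanishes on an interval $J$ of positive length, and takes positive values on both sides of $J$. Let $J'$ be the middle third of $J$. There are $t_0>0$ and two sequences of initial conditions, both starting from $f_0$, such that for each $t\in(0,t_0]$:
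\begin{itemize}
\item for the first, $\min_{J'}u_L(\cdot,t)=0$ w.h.p.;
\item for the second, $\min_{J'}u_L(\cdot,t)\ge c(t)$ w.h.p., where $c(t)>0$.
\end{itemize}
\end{proposition}

We leave open the description of merging droplets under additional microscopic assumptions on the initial condition.

\subsection{Method of proof and related work}

Problem \eqref{fbp} is the one-dimensional flame propagation problem of Caffarelli and V\'azquez \cite{CV}. See \cite{FGK} for local classical solutions, and \cite{PY} for non-uniqueness phenomena. The value of $d_\gl$ was inferred in \cite{Lac} from the equilibrium results of \cite{LT}. The idea of combining monotonicity with the decay of the area is also taken from \cite{Lac}.

Unlike \cite{Lac}, we never follow the microscopic contact points. As in the entropy method of Guo, Papanicolaou and Varadhan \cite{GPV}, we use that the Dirichlet form is $O(1/L)$ at most times. The new observation is that a peak (an up-step followed by a down-step) can be moved along the polymer at the price of one flip per site, even through the pinned region. The suitably weighted density of peaks is therefore continuous across the free boundary. It equals $(1-u_x^2)/4$ on one side and $(1-d_\gl^2)/4$ on the other, which gives the contact slope. This is a microscopic analogue of the domain variation identity used by Weiss \cite{Wei}.

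For Theorems \ref{th:gap} and \ref{th:cutoff}, we combine this with the field dynamics of Chen, Feng, Yin and Zhang \cite{CFYZ}, in the form given by Chen and Eldan \cite{CE}, and with an induction on the length.

\subsection{Organization of the paper}

Section \ref{s:pde} contains the analysis of the free boundary problem, and Section \ref{s:prelim} some a priori estimates. Section \ref{s:static}, the core of the paper, derives the contact slope. Theorems \ref{th:pde} and \ref{th:main} are proved in Section \ref{s:main}, and Theorems \ref{th:gap} and \ref{th:cutoff} in Section \ref{s:mix}. Proposition \ref{several} is proved in the appendix.

\section{The free boundary problem}\label{s:pde}

\subsection{A droplet remains a droplet}

\begin{lemma}\label{conn}
Let $u\ge0$ be continuous on $[-1,1]\times[0,\infty)$, vanish at $x=\pm1$, and solve the heat equation in $\{u>0\}\cap\{t>0\}$. If $u(\cdot,0)\equiv0$ then $u\equiv0$. If $\{u(\cdot,0)>0\}$ is an interval, then so is $\{u(\cdot,t)>0\}$ for every $t$.
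\end{lemma}

\begin{proof}
Let $R=[-1,1]\times[0,t_1]$. By the maximum principle, every connected component of $\{u>0\}\cap R$ meets $\{t=0\}$. This proves the first claim. In the second case it shows that $\{u>0\}\cap R$ is connected.

Suppose that $x_1<x_0<x_2$, that $u(x_0,t_1)=0$, and that $u(x_i,t_1)>0$ for $i=1,2$. Join $(x_1,t_1)$ to $(x_2,t_1)$ by a path in $R$ along which $u\ge m>0$. Let $O$ be the component of $\{u<m\}\cap R$ containing $(x_0,t_1)$. It cannot cross the path, so it meets neither the bottom nor the lateral sides of $R$. Also $u=m$ on its boundary relative to $R$.

Let $t'>0$ be the first time at which $u$ takes the value $m/2$ in $\overline O$. In $O\cap\{t\le t'\}$ the function $u$ is positive, hence solves the heat equation. The minimum principle gives $u\ge m$ there, a contradiction.
\end{proof}

\subsection{Comparison of solutions}

\begin{lemma}\label{comp}
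If $u$ and $v$ are solutions with slopes $d$ and $d'$, then
$$\int(u-v)_+(x,t)\,dx\le\int(u-v)_+(x,0)\,dx+2(d'-d)_+\,t .$$
Moreover, for almost every $t$ such that $u(\cdot,t)\not\equiv0$,
\begin{equation}\label{area}
\frac{d}{dt}\int u\,dx=u_x(r-,t)-u_x(l+,t)\le-2d.
\end{equation}
\end{lemma}

\begin{proof}
For almost every $t$, the functions $u_t$ and $v_t$ are in $L^2(-1,1)$ and vanish almost everywhere on the zero sets of $u$ and $v$ respectively. Integrating $u_t=u_{xx}$ over $(l,r)$ gives \eqref{area}.

Let $h=u-v$. The function $t\mapsto\int h_+$ is locally absolutely continuous on $(0,\infty)$, with derivative $\int_{\{h>0\}}h_t$. Fix a typical $t$, and a component $I=(\alpha,\beta)$ of $\{h(\cdot,t)>0\}$. Then $u>0$ on $I$. Let $n_I\in\{0,1,2\}$ be the number of endpoints $l_v,r_v$ of $\{v>0\}$ which lie in $I$. At each of them $v_x$ jumps upwards by $d'$, and elsewhere in $I$ we have $h_t=h_{xx}$. Hence
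$$\int_Ih_t=h_x(\beta-)-h_x(\alpha+)+d'n_I .$$
Since $h$ is positive in $I$ and vanishes at its endpoints, $h_x(\alpha+)\ge0\ge h_x(\beta-)$.

If $l_v\in I$, then $v=0$ on $[\alpha,l_v]$. Thus $\alpha$ is the left endpoint of $\{u>0\}$, and $h_x(\alpha+)\ge d$. In the same way $h_x(\beta-)\le-d$ if $r_v\in I$. Therefore $\int_Ih_t\le(d'-d)n_I$. We conclude by summing over $I$, as $\sum_In_I\le2$.
\end{proof}

\subsection{The extinction time of the largest profile}

Let $\Lambda(x):=1-|x|$.

\begin{lemma}\label{tent}
For $\gl\in(2,\infty)$, a solution $u$ with slope $d=d_\gl$ and datum $\Lambda$ first vanishes at time $T_\gl$.
\end{lemma}

\begin{proof}
Let $v$ be the solution of the heat equation with datum $\Lambda$ and Dirichlet condition. Its Fourier expansion gives $\int v(x,t)dx=A(t)$.

On $[-1,0]$, $v_x$ solves the heat equation with initial value $1$, Neumann condition at $-1$ and Dirichlet condition at $0$. So $\sigma(t):=v_x(-1,t)$ decreases strictly from $1$ to $0$. Let $t_*$ be defined by $\sigma(t_*)=d$. Since $A'=-2\sigma$, the minimum which defines $T_\gl$ is attained at $t_*$.

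On $[0,t_*]$, $v$ is a solution with slope $d$, so $u=v$ there by Lemma \ref{comp}. The same lemma gives $u\le v$ at all times. For $t>t_*$ the slope of $u$ at $\pm1$ is thus less than $d$ in absolute value. By Definition \ref{def}(iii), $l>-1$ and $r<1$ for almost every $t>t_*$ before extinction, and equality holds in \eqref{area}. So $u$ vanishes at time $t_*+A(t_*)/(2d)$.
\end{proof}

\section{Preliminaries}\label{s:prelim}

\subsection{Monotonicity}

All initial conditions and all values of $\gl$ can be coupled in such a way that $\eta(0)\le\eta'(0)$ and $\gl\ge\gl'$ imply $\eta(t)\le\eta'(t)$ for all $t$; see \cite[Section 2.2.1]{CMT}. The coupling updates the same site with the same uniform variable in all copies, so it also applies on a subinterval with ordered boundary values.

Each $f_0\in\cF$ is approximated by the largest path below $Lf_0(\cdot/L)+1$. The minimum of two paths is a path. Hence, if a dynamics starts from $f_0$ and $g_0\in\cF$ satisfies $g_0\le f_0$, we can place below it a dynamics which starts from $g_0$.

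\subsection{Equilibrium estimates}

For $\gl>2$ let
$$w_\gl:=\frac{\gl-1}{\gl^2}=\frac{1-d_\gl^2}4 ,\qquad a_0:=1,\qquad a_n:=\gl w_\gl^nZ_n\quad(n\ge1).$$
We write $z_x:=\ind_{\{\eta_x=0\}}$. The following facts are classical.

\begin{lemma}\label{renewal}
Uniformly in $L$, and in $\gl$ in a compact subset of $(2,\infty)$:
\begin{itemize}
\item[(i)] $c\le a_L\le C$, and $\pi(z_x)\ge c$ if $x+L$ is even;
\item[(ii)] $|\Cov_\pi(z_x,z_y)|\le Ce^{-c|x-y|}$;
\item[(iii)] a given interval of length $n$ contains no contact with $\pi$-probability at most $Ce^{-cn}$.
\end{itemize}
\end{lemma}

\begin{proof}
Excursions are counted by the Catalan numbers, with generating function $(1-\sqrt{1-4s})/2$. Hence
$$\sum_{n\ge0}a_n(s/w_\gl)^n=\frac{2/\gl}{\sqrt{1-4s}-d_\gl}.$$
The only singularity in $|s|<1/4$ is a simple pole at $w_\gl$. Thus $a_n=a_\infty+O(e^{-cn})$ with $a_\infty>0$, uniformly on compact sets of $\gl$.

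For $x=2i-L\le y=2j-L$ we have $\pi(z_x)=a_ia_{L-i}/a_L$ and $\pi(z_xz_y)=a_ia_{j-i}a_{L-j}/a_L$. This gives (i) and (ii). A given interval of length $2k$ is an excursion with probability at most $C(4w_\gl)^k$, and (iii) follows by summation.
\end{proof}

\subsection{Tightness}

\begin{lemma}\label{tight}
Let $\gl\in[0,\infty]$, and let the dynamics start from $f_0\in\cF$. Every subsequence of $(u_L)$ has a further subsequence which converges in law, locally uniformly. Almost surely, a limit point $u$ takes values in $\cF$, has initial value $f_0$, solves the heat equation in $\{u>0\}\cap\{t>0\}$, and satisfies
\begin{equation}\label{holder}
|u(x,t)-u(x,s)|\le C|t-s|^{1/2},
\end{equation}
where $C$ is a universal constant.
\end{lemma}

\begin{proof}
Let $G$ be smooth, with spatial support in $(-1,1)$, and set $Y_t:=L^{-1}\sum_xG(x/L,t)u_L(x/L,t)$. The jumps of $Y$ have size $O(L^{-2})$ and total rate $O(L^3)$. By Doob's inequality, the martingale part of $Y$ tends to zero locally uniformly, in probability.

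When $\eta_x\ge3$ we have $\cL\eta_x=\Delta\eta_x:=\eta_{x+1}+\eta_{x-1}-2\eta_x$. So whenever $u_L\ge3/L$ on the support of $G(\cdot,t)$, the drift of $Y$ is $\int u_L(G_t+G_{xx})dx+o(1)$.

Take $G=\rho_h(\cdot-x_0)$, where $\rho_h$ is a standard mollifier of radius $h$ and $|x_0|<1-h$. Then $|Y_t-u_L(x_0,t)|\le h+o(1)$. While $Y_t>3h$ the formula for the drift applies, and one integration by parts bounds the drift by $C/h$. Hence $\max(Y_t,3h)$ is $(C/h)$-Lipschitz up to an error $o(1)$. It follows that w.h.p., for all $s,t\le T$,
$$|u_L(x_0,t)-u_L(x_0,s)|\le6h+C|t-s|/h .$$
This bound is trivial for $|x_0|\ge1-h$. As $u_L$ is $1$-Lipschitz in space, tightness and \eqref{holder} follow.

Finally let $G$ be supported in a compact rectangle of $(-1,1)\times(0,\infty)$. The formula for the drift shows that $\iint u(G_t+G_{xx})=0$ almost surely on the event that $u>0$ in this rectangle. Countably many $G$ suffice to obtain the heat equation.
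\end{proof}

\subsection{Two energy estimates}

Let $\varphi_{L,t}\ge0$ be such that $\eta(L^2t)$ has law $\varphi_{L,t}^2\pi$.

\begin{lemma}\label{energy}
Let $\gl\in(2,\infty)$ and $K:=\log(4\gl)$. For any initial condition,
\begin{equation}\label{entropy}
\int_0^\infty L\,\cE(\varphi_{L,t})\,dt\le K.
\end{equation}
Moreover, every limit point $u$ satisfies $\iint u_t^2\le16K$ almost surely.
\end{lemma}

\begin{proof}
As $\min\pi\ge e^{-KL}$, the initial entropy relative to $\pi$ is at most $KL$. Its derivative in $t$ is at most $-4L^2\cE(\varphi_{L,t})$, by the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. This gives \eqref{entropy}.

For the second bound we use Davies' method \cite{Dav}. For $\Phi:\Omega_L\to\mathbb R$ let $\kappa(\Phi):=\max_\eta\sum_xc_x(\cosh\nabla_x\Phi-1)$. By reversibility,
$$\pi\big(he^{-\Phi}\cL(e^\Phi h)\big)=\sum_x\pi\big(c_x[\cosh(\nabla_x\Phi)h(\eta)h(\eta^x)-h(\eta)^2]\big)\le\kappa(\Phi)\pi(h^2).$$
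So $e^{-\Phi}e^{t\cL}e^\Phi$ has norm at most $e^{t\kappa(\Phi)}$ on $L^2(\pi)$.

Fix $t_0<\dots<t_n$ and continuous functions $g_1,\dots,g_n$. For $\Phi_i:=L^{-1}\sum_xg_i(x/L)\eta_x$ we have $L\kappa(\Phi_i)\le4\|g_i\|_2^2+o(1)$. By the Markov property, the stationary chain satisfies
$$\E\exp\sum_i\big[\Phi_i(\eta(L^2t_i))-\Phi_i(\eta(L^2t_{i-1}))\big]\le\exp\Big(4L\sum_i(t_i-t_{i-1})\|g_i\|_2^2+o(L)\Big).$$
Changing the initial law costs a factor at most $e^{KL}$. Markov's inequality then shows that, almost surely,
$$\sum_i\int g_i\,\big(u(\cdot,t_i)-u(\cdot,t_{i-1})\big)\le4\sum_i(t_i-t_{i-1})\|g_i\|_2^2+K .$$
By density this holds simultaneously for all $(t_i,g_i)$. Optimizing over the $g_i$ gives $\sum_i\|u(\cdot,t_i)-u(\cdot,t_{i-1})\|_2^2/(t_i-t_{i-1})\le16K$ for every partition, which is the claim.
\end{proof}

\section{Measures with small Dirichlet form}\label{s:static}

\subsection{Statement and consequences}

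There is no time variable in this section. We consider a sequence of lengths $L\to\infty$, parameters $\gl_L\to\gl\in(2,\infty)$, and real functions $\varphi=\varphi_L$ on $\Omega_L$ such that
\begin{equation}\label{hyp}
\pi(\varphi^2)=1,\qquad\limsup_{L\to\infty}L\,\cE(\varphi)\le M<\infty .
\end{equation}
We set $\nu:=\varphi^2\pi$ and $d:=d_\gl$. In finite volume formulas we write $\gl$ for $\gl_L$. Besides $z_x$, we use
$$q_x:=\ind_{\{\eta_{x-1}=\eta_{x+1}=0\}},\qquad
w_x:=\gl^{-q_x}\ind_{\{\eta_{x-1}=\eta_{x+1}=\eta_x-1\}},$$
with $q_{-L}=w_{-L}=0$ and $z_{-L}=1$. Thus $w_x$ counts a peak at $x$, with weight $1/\gl$ if the peak stands on the wall.

Let $f_L(s):=\eta_{Ls}/L$. Let $w^L,q^L,z^L$ be the step functions equal to $w_x,q_x,z_x$ on $[x/L,(x+1)/L)$. We regard
$$X_L:=(f_L,w^L,q^L,z^L)$$
as an element of $\cF\times B^3$. Here $\cF$ carries the uniform distance, and $B$ is the set of measurable functions $[-1,1]\to[0,1]$ with the uniform distance between primitives. This space is compact, and convergence in $B$ is weak convergence. A flip moves $X_L$ by $O(1/L)$.

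Passing to a subsequence, we assume that under $\nu$ the variable $X_L$ converges in law to $X=(f,w,q,z)$. We set $p:=1-4w$.

\begin{proposition}\label{static}
Almost surely:
\begin{itemize}
\item[(a)] $p\in H^1(-1,1)$, so that $p$ is continuous on $[-1,1]$;
\item[(b)] $q=(1-1/\gl)z=\gl wz$ almost everywhere;
\item[(c)] $p=(f')^2+2dq$ almost everywhere;
\item[(d)] $p(\pm1)\ge d^2$.
\end{itemize}
Moreover $\E\int(f')^2\le C\sqrt M$.
\end{proposition}

\begin{corollary}\label{cor}
Almost surely the following holds.
\begin{itemize}
\item[(i)] If $\{f>0\}$ is a non-empty interval $(l,r)$, then $\lim_{h\downarrow0}h^{-1}\int_l^{l+h}(f')^2$ exists. It is at least $d^2$, and equals $d^2$ if $l>-1$. The symmetric statement holds at $r$.
\item[(ii)] If $f\equiv0$, then $z\equiv(\gl-2)/(2\gl-2)>0$.
\item[(iii)] If $M=0$, then $f\equiv0$.
\end{itemize}
\end{corollary}

\begin{proof}
Since $\int f_Lz^L=O(1/L)$, we have $z=0$ almost everywhere on $\{f>0\}$. By (b) and (c), $p=(f')^2$ there.

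Almost everywhere on $\{f=0\}$ we have $f'=0$, hence $p=2d(1-1/\gl)z$. Also (b) says that $z(w-w_\gl)=0$, that is, $z(p-d^2)=0$. So $p\in\{0,d^2\}$ almost everywhere on $\{f=0\}$.

By (a), $p$ is therefore constant on every interval on which $f$ vanishes. By (d), the constant is $d^2$ if this interval contains $-1$ or $1$. This proves (ii). It also proves (i), where the limit is $p(l)$. Item (iii) follows from the last bound of the proposition.
\end{proof}

The proof of the proposition rests on two lemmas. Below, $F$ denotes a Lipschitz function on $\cF\times B^3$. It is evaluated at $X_L$ under $\nu$, and at $X$ under $\E$.

\subsection{The current through a site}

For $|x|<L$ set
$$j_x:=\Delta\eta_x+2q_x-2(1-1/\gl)z_x .$$

\begin{lemma}\label{current}
For every $G:\Omega_L\to\mathbb R$,
$$|\nu(Gj_x)|\le C\|G\|_\infty\cE_x(\varphi)^{1/2}+\|\nabla_xG\|_\infty .$$
Consequently, for every family $(G_x)$,
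\begin{equation}\label{sumcur}
\Big|\nu\Big(\sum_xG_xj_x\Big)\Big|\le C\max_x\|G_x\|_\infty\big(L\cE(\varphi)\big)^{1/2}+\sum_x\|\nabla_xG_x\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
The value of $j_x$ is $0$ if $c_x=0$, it is $2/\gl$ at a contact, and it is $\eta^x_x-\eta_x=\pm2$ otherwise. Hence $\pi(\eta)j_x(\eta)=-\pi(\eta^x)j_x(\eta^x)$ and $|j_x|\le2\min(1,c_x)$. The antisymmetry gives
$$\nu(Gj_x)=-\tfrac12\pi\big(j_x\,G\,\nabla_x(\varphi^2)\big)-\tfrac12\pi\big(j_x\,\varphi(\eta^x)^2\,\nabla_xG\big).$$
The measure $|j_x|\pi$ is invariant under the flip at $x$. The second term is thus at most $\|\nabla_xG\|_\infty$ in absolute value. The first is bounded by the Cauchy--Schwarz inequality, and \eqref{sumcur} follows from another application of it.
\end{proof}

\subsection{Moving a peak}

For $\zeta\in\Omega_{L-1}$ and $|x|<L$, let $\iota_x\zeta\in\Omega_L$ be the path $\zeta$ with a peak inserted at $x$:
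$$(\iota_x\zeta)_y:=\begin{cases}\zeta_{y+1}&\text{if }y<x,\\ \zeta_x+1&\text{if }y=x,\\ \zeta_{y-1}&\text{if }y>x.\end{cases}$$
Between $x$ and $y$, the paths $\iota_x\zeta$ and $\iota_y\zeta$ differ by a shift of two sites, apart from the inserted peak. Elsewhere they agree. Hence, uniformly in $\zeta,x,y$,
\begin{equation}\label{close}
\operatorname{dist}\big(X_L(\iota_x\zeta),X_L(\iota_y\zeta)\big)=O(1/L).
\end{equation}
Set $m(\zeta):=\gl^{N(\zeta)}/Z_L$ and $\psi_\zeta(x):=\varphi(\iota_x\zeta)$.

\begin{lemma}\label{peak}
For every $G:\Omega_L\to\mathbb R$ and $|x|<L$,
\begin{equation}\label{repr}
\nu(Gw_x)=\sum_\zeta m(\zeta)\psi_\zeta(x)^2G(\iota_x\zeta).
\end{equation}
In particular $\sum_\zeta m(\zeta)\psi_\zeta(x)^2\le1$. Furthermore
\begin{equation}\label{H1}
\sum_\zeta m(\zeta)\sum_{x=-L+1}^{L-2}\big(\psi_\zeta(x+1)-\psi_\zeta(x)\big)^2\le C\cE(\varphi).
\end{equation}
\end{lemma}

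\begin{proof}
The map $\iota_x$ is a bijection from $\Omega_{L-1}$ onto the set of paths with a peak at $x$. It adds one contact if $\zeta_x=0$, and none otherwise. Thus $\pi(\iota_x\zeta)w_x(\iota_x\zeta)=m(\zeta)$, which is \eqref{repr}.

The path $\iota_{x+1}\zeta$ is obtained from $\iota_x\zeta$ by a single flip. This flip is at $x+1$ if $\zeta_{x+1}>\zeta_x$, and at $x$ otherwise. A given transition arises in this way from at most two pairs $(x,\zeta)$. Since $m(\zeta)\le\pi(\iota_x\zeta)$ and the non-zero rates are bounded below, \eqref{H1} follows.
\end{proof}

We record one consequence. For $x<y$ we have $(\iota_y\zeta)_x=\zeta_{x+1}$, so that
$$\nu(Fz_xw_y)=\sum_\zeta m(\zeta)\ind_{\{\zeta_{x+1}=0\}}\psi_\zeta(y)^2F\big(X_L(\iota_y\zeta)\big).$$
We compare this with the same expression for $y=x+1$, using $q_{x+1}=\gl z_xw_{x+1}$. By \eqref{close}, \eqref{H1} and Cauchy--Schwarz,
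$$|\nu(Fq_{x+1})-\gl\nu(Fz_xw_y)|\le C\|F\|_\infty\big((y-x)\cE(\varphi)\big)^{1/2}+C_F/L.$$
Let $\langle w\rangle_\delta(s):=\delta^{-1}\int_s^{s+\delta}w$. Averaging over $y\in(x,x+\delta L]$, we obtain
\begin{equation}\label{factor}
\limsup_{L\to\infty}\max_{-L\le x\le(1-2\delta)L}\Big|\nu\Big(F\big[q_{x+1}-\gl z_x\langle w^L\rangle_\delta(x/L)\big]\Big)\Big|\le C\|F\|_\infty\sqrt{\delta M}.
\end{equation}
The constant $C$ does not depend on $F$ or $\delta$.

\subsection{Proof of Proposition \ref{static}}

\subsubsection*{Proof of (a)}
Let $G(s,X)=\sum_{i\le n}F_i(X)g_i(s)$, with $F_i$ Lipschitz and $g_i\in C_c^\infty(-1,1)$. Set $G_\zeta(x):=G(x/L,X_L(\iota_0\zeta))$. By \eqref{close}, \eqref{repr} and a summation by parts,
$$\nu\Big(\int w^L\,\partial_sG(s,X_L)\,ds\Big)=-\sum_\zeta m(\zeta)\sum_x\big(\psi_\zeta(x+1)^2-\psi_\zeta(x)^2\big)G_\zeta(x)+o(1).$$
By Cauchy--Schwarz and \eqref{H1}, the square of the double sum is at most
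\begin{multline*}
C\cE(\varphi)\sum_\zeta m(\zeta)\sum_x\big(\psi_\zeta(x)^2+\psi_\zeta(x+1)^2\big)G_\zeta(x)^2\\
\le2CL\cE(\varphi)\Big[\nu\Big(\int G(s,X_L)^2ds\Big)+o(1)\Big],
\end{multline*}
where we used \eqref{close} and \eqref{repr} again. In the limit,
$$\Big|\E\int w\,\partial_sG\Big|\le C\sqrt M\Big(\E\int G^2\Big)^{1/2}.$$
Such functions $G$ are dense in $L^2(ds\otimes\operatorname{law}(X))$. So there is $w'$ in this space with $\E[F\int wg']=-\E[F\int w'g]$ for all $F$ and $g$. Letting $g$ range over a countable dense set, we see that almost surely $w'$ is the weak derivative of $w$.

\subsubsection*{Proof of (b)}
Let $g\in C_c^\infty(-1,1)$. Apply \eqref{sumcur} to $G_x=Fg(x/L)/L$. The right-hand side is $O(1/L)$. A summation by parts gives
\begin{equation}\label{lap}
L^{-1}\sum_xg(x/L)\Delta\eta_x=O(1/L).
\end{equation}
Hence $\E[F\int g\,(q-(1-1/\gl)z)]=0$, which proves the first identity.

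Next multiply the expression in \eqref{factor} by $g(x/L)/L$ and sum over $x$. For small $\delta$ we get $\E[F\int g\,(q-\gl z\langle w\rangle_\delta)]=O(\sqrt\delta)$. Letting $\delta\to0$ proves the second identity.

\subsubsection*{Proof of (c) and of the last bound}
Let $\xi_x:=\eta_{x+1}-\eta_x$, and
$$b_x:=\Big(\frac{\eta_{x-1}+\eta_{x+1}}2-1\Big)_+=\frac{\eta_{x-1}+\eta_{x+1}}2-1+q_x,\qquad b_{\pm L}:=0.$$
Then $\nabla_xb_x=0$, and $b_x=0$ whenever $q_x=1$ or $z_x=1$. The following identities are checked by inspection, for $-L<x<L-1$:
\begin{align*}
\xi_x(b_{x+1}-b_x)&=\tfrac12(\xi_{x-1}\xi_x+\xi_x\xi_{x+1})+q_x+q_{x+1},\\
\xi_{x-1}\xi_x&=1-4w_x-4(1-1/\gl)q_x-\Delta\eta_x .
\end{align*}
For smooth $g$, the bound \eqref{lap} holds whether or not $g$ vanishes at $\pm1$. Hence
\begin{equation}\label{bsum}
L^{-1}\sum_xg(x/L)\,\xi_x(b_{x+1}-b_x)=\int g\,(1-4w^L-2dq^L)+o(1).
\end{equation}

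Extend $f_L$ by zero, and let $\chi_L:=\rho_\delta*(f_L-2\delta)_+$. Define $\chi$ from $f$ in the same way. We have $|\chi_L-f_L|\le3\delta$, and $\chi_L$ vanishes wherever $f_L\le\delta$. A flip changes $\chi_L$ by $O(\delta^{-1}L^{-2})$. Set
$$G_x:=F\,g(x/L)\big(b_x/L-\chi_L(x/L)\big).$$
For large $L$, $G_x$ vanishes if $x=\pm L$, $q_x=1$ or $z_x=1$. In particular $G_xj_x=G_x\Delta\eta_x$. Also $\|G_x\|_\infty=O(\delta)$ and $\sum_x\|\nabla_xG_x\|_\infty=O(\delta)+o(1)$, where $O(\delta)$ depends only on $F$ and $g$. By \eqref{sumcur} and a summation by parts,
$$\nu\Big(\sum_x\xi_x(G_{x+1}-G_x)\Big)=O(\delta)+o(1).$$
The terms in which the increment falls on $g$ contribute $O(\delta)$. For the other terms we use \eqref{bsum}, the weak convergence of $f_L'$, and the uniform convergence of $\chi_L'$. This yields
$$\E\Big[F\int g\,(p-2dq-\chi'f')\Big]=O(\delta).$$
As $\delta\to0$, $\chi'$ stays bounded by $1$ and converges weakly to $f'$. This proves (c).

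Finally apply \eqref{sumcur} to $G_x=b_x/L$, for which $\|G_x\|_\infty\le1$ and $\nabla_xG_x=0$. By \eqref{bsum} with $g=1$, we get $\E\int(p-2dq)\le C\sqrt M$. In view of (c), this is the last bound.

\subsubsection*{Proof of (d)}
By symmetry we consider only the point $-1$. In this step we relabel the sites as $0,\dots,2L$. Fix $\beta\in(0,1)$, and let $0\le F\le1$. Lemma \ref{current} gives
\begin{equation}\label{bd}
\nu\Big(F\sum_{k=1}^{2L-1}\beta^kj_k\Big)\longrightarrow0 .
\end{equation}
Since $\eta\ge0$ and $\eta_1=\eta_{2L-1}=1$,
$$\sum_{k=1}^{2L-1}\beta^k\Delta\eta_k=(1-\beta)^2\sum_{k=1}^{2L-1}\beta^{k-1}\eta_k-1-\beta^{2L}\ge-1-o(1).$$
Let $\Sigma:=\sum_{k=0}^L\beta^kz_k$, so that $1\le\Sigma\le(1-\beta)^{-1}$. As $z_0=1$ and $1-1/\gl=\gl w_\gl$, we find
$$\sum_{k=1}^{2L-1}\beta^kj_k\ge d+2\beta\sum_{k=0}^L\beta^kq_{k+1}-2\gl w_\gl\Sigma-o(1).$$
By \eqref{factor}, we may replace $q_{k+1}$ by $\gl z_k\langle w^L\rangle_\delta(-1)$ inside the expectation. Moving the averaging window to $-1$ costs $O(k/(\delta L))$, which is negligible after summation against $\beta^k$. Thus \eqref{bd} implies
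$$\limsup_{L\to\infty}\nu\Big(F\Big[d+2\gl\big(\beta\langle w^L\rangle_\delta(-1)-w_\gl\big)\Sigma\Big]\Big)\le C_\beta\sqrt{\delta M}.$$
If $F$ vanishes outside the open set $\{\beta\langle w\rangle_\delta(-1)>w_\gl\}$, it follows that $d\,\E[F]\le C_\beta\sqrt{\delta M}$. Letting $F$ increase to the indicator of this set,
$$\Pb\big(\beta\langle w\rangle_\delta(-1)>w_\gl\big)\le C_\beta\sqrt{\delta M}/d.$$
Now let $\delta\to0$, using (a) and Fatou's lemma, and then let $\beta\uparrow1$. We obtain $w(-1)\le w_\gl$ almost surely, that is, $p(-1)\ge d^2$. \qed

\section{Proof of Theorems \ref{th:pde} and \ref{th:main}}\label{s:main}

\subsection{The case $\gl\in(2,\infty)$}

Let $u$ be the limit in law of $u_L$ along a subsequence. By Lemmas \ref{conn}, \ref{tight} and \ref{energy}, it almost surely satisfies (i) and (ii) of Definition \ref{def}.

By \eqref{entropy} and Fatou's lemma, $\liminf L\cE(\varphi_{L,t})<\infty$ along this subsequence for almost every $t$. For such $t$, \eqref{hyp} holds along a further subsequence, and the corresponding profile $f$ has the law of $u(\cdot,t)$. So $u(\cdot,t)$ almost surely has the property of Corollary \ref{cor}(i), which is a Borel property of the profile.

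By Fubini's theorem, almost surely this property holds for almost every $t$. For almost every $t$, the limits $u_x(l+,t)\ge0$ and $u_x(r-,t)\le0$ exist as well. Definition \ref{def}(iii) follows, with $d=d_\gl$.

Thus $u$ is almost surely a solution with datum $f_0$. By Lemma \ref{comp} there is only one such solution, which proves Theorem \ref{th:main}(i).

Every $d\in(0,1)$ is of the form $d_\gl$, so we have also proved existence in Theorem \ref{th:pde}. The other assertions of that theorem follow from Lemma \ref{comp}, and from the first claim of Lemma \ref{conn}.

\subsection{The case $\gl\in[0,2]$}

Let $u$ be a limit point. If $f_0\equiv0$, then $u\equiv0$ by Lemma \ref{conn}. Otherwise let $g_0\in\cD$ be equal to $f_0$ on one component of $\{f_0>0\}$, and to zero elsewhere. By monotonicity and the previous case, $u$ lies above the solution $u^d$ with datum $g_0$, for every $d\in(0,1)$.

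Let $v$ solve the heat equation with datum $g_0$ and Dirichlet condition. Lemma \ref{comp} gives $\int(v-u^d)_+\le2dt$. Letting $d\to0$ we get $u\ge v>0$ in $(-1,1)\times(0,\infty)$. By Lemma \ref{tight}, $u$ then solves the heat equation in the whole strip, and this identifies it.

\subsection{The case $\gl=\infty$}

By monotonicity, a limit point $u$ satisfies $u\le u^1$. By \eqref{area}, $\int u^1(x,t)dx\le(\int f_0-2t)_+$. It is therefore enough to prove
\begin{equation}\label{lowarea}
\int u(x,t)\,dx\ge\int f_0-2t .
\end{equation}
We can approximate $f_0$ from below by piecewise affine droplets. By monotonicity we may thus assume that $f_0$ is piecewise affine. Then $\{f_0>y\}$ is an interval for all small $y>0$. Lemma \ref{conn}, applied to $(u-y)_+$, shows that the same is true of $\{u(\cdot,t)>y\}$.

Let $\gep$ be small. Let $\Theta$ be smooth and convex, with $\Theta=0$ on $[0,\gep]$ and $\Theta'=1$ on $[2\gep,\infty)$. The function $x\mapsto\Theta'(u(x,t))$ is unimodal with values in $[0,1]$, so its total variation is at most $2$. Since $|u_x|\le1$,
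$$\frac d{dt}\int\Theta(u)\,dx=-\int\Theta''(u)u_x^2\,dx\ge-\int\big|\partial_x\Theta'(u)\big|\,dx\ge-2 .$$
Integrating in time and letting $\gep\to0$ gives \eqref{lowarea}. \qed

\section{Proof of Theorems \ref{th:gap} and \ref{th:cutoff}}\label{s:mix}

\subsection{Cutting the polymer at random contacts}

Mark each contact of $\eta$ independently with probability $\theta:=L^{-1/2}$. The marks cut $[-L,L]$ into blocks. Let $\mathcal B_\gep$ be the event that some block has length larger than $2\gep L$. We write $\Pb_\nu$ for the joint law of the path and the marks when $\eta$ has law $\nu$.

\begin{lemma}\label{marks}
Let $[a,b]\subset(2,\infty)$ and $\gep>0$. If $L$ is large enough, then for all $\gl\in[a,b]$ and all $\varphi$ with $\pi(\varphi^2)=1$,
\begin{equation}\label{poinc}
\Var_\pi(\varphi)\le2\,\cE(\varphi)\max_{n\le\gep L}\Trel\big((1-\theta)\gl,n\big)+2\,\Pb_{\varphi^2\pi}(\mathcal B_\gep).
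\end{equation}
The last term tends to zero along any sequence which satisfies \eqref{hyp} and for which $f_L\to0$ in probability.
\end{lemma}

\begin{proof}
We first show that conditioning on the marks removes little variance, following \cite{CFYZ,CE}. Let $\eta$ have law $\pi$, and let $(U_x)$ be independent uniform variables on $[0,1]$. Let $S_t$ be the set of contacts $x$ with $U_x\le t$. Given $S_t$, the pieces of $\eta$ in the blocks are independent, and each has the pinning law with parameter $(1-t)\gl$. We denote this conditional law by $\pi_t$, and set $V(t):=\E\Var_{\pi_t}(\varphi)$.

The set $S_t$ is a thinning of $S_{t+h}$. Hence $V(t)-V(t+h)$ is the mean of the conditional variance of $\pi_{t+h}(\varphi)$ given $S_t$. Given $S_t$, a new mark appears at $x\notin S_t$ at rate $\pi_t(z_x)/(1-t)$. It changes the conditional mean of $\varphi$ by $\Cov_{\pi_t}(\varphi,z_x)/\pi_t(z_x)$. Therefore
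$$V'(t)=-\frac1{1-t}\,\E\sum_x\frac{\Cov_{\pi_t}(\varphi,z_x)^2}{\pi_t(z_x)},$$
where the sum is over the sites $x\notin S_t$ with $|x|<L$ and $x+L$ even.

For $t\le\theta$ and $L$ large, Lemma \ref{renewal} applies in each block. The denominators are thus bounded below, and the covariance matrix of $(z_x)$ has bounded operator norm. So the sum is at most $C\Var_{\pi_t}(\varphi)$, and
$$V(\theta)\ge(1-\theta)^C\Var_\pi(\varphi).$$

We now bound $V(\theta)$ from above. On $\mathcal B_\gep$ we use $\Var_{\pi_\theta}(\varphi)\le\pi_\theta(\varphi^2)$, which contributes $\Pb_{\varphi^2\pi}(\mathcal B_\gep)$. Outside $\mathcal B_\gep$ we use the Poincar\'e inequality for the product measure $\pi_\theta$, whose constant is the largest relaxation time of a block. The rates with parameter $(1-\theta)\gl$ are at most $(1-\theta)^{-1}$ times those with parameter $\gl$. So the conditional Dirichlet form has mean at most $(1-\theta)^{-1}\cE(\varphi)$. This proves \eqref{poinc}, since $(1-\theta)^{-C-1}\le2$ for large $L$.

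For the last claim, divide $[-L,L]$ into $O(1/\gep)$ equal intervals of length at most $\gep L/2$. On $\mathcal B_\gep$ one of them carries no mark. By Corollary \ref{cor}(ii), applied along subsequences, w.h.p.\ each of them contains at least $c\gep L$ contacts. As $(1-\theta)^{c\gep L}\to0$, the claim follows.
\end{proof}

\subsection{The relaxation time: proof of Theorem \ref{th:gap}}

Fix $a'\in(2,a)$. We claim that there are $C_0$ and $L_0$ such that, for $L\ge L_0$ and $\gl\in[a',b]$,
\begin{equation}\label{rec}
\Trel(\gl,L)\le\max\Big\{C_0L,\ 4\max_{n\le L/8}\Trel\big((1-L^{-1/2})\gl,n\big)\Big\}.
\end{equation}
If not, there are $L\to\infty$ and a convergent sequence $\gl_L$ in $[a',b]$ such that $\Trel(\gl_L,L)/L\to\infty$ and $\Trel(\gl_L,L)$ exceeds the second term of the maximum. Let $\varphi$ be an eigenfunction with $\pi(\varphi)=0$, $\pi(\varphi^2)=1$ and $\cE(\varphi)=1/\Trel(\gl_L,L)$. Then \eqref{hyp} holds with $M=0$, so $f_L\to0$ in probability by Corollary \ref{cor}(iii). Lemma \ref{marks} with $\gep=1/8$ now gives $1\le\frac12+o(1)$, a contradiction.

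Enlarge $L_0$ so that $a(1-2L_0^{-1/2})\ge a'$. By \eqref{rec}, the ratio $\Trel(\gl,L)/L$ is either at most $C_0$, or at most half of the same ratio for a length $n\le L/8$ and the parameter $(1-L^{-1/2})\gl$.

Start from $\gl\in[a,b]$, and iterate until the first alternative occurs or the length falls below $L_0$. The lengths $L_i\ge L_0$ which are visited satisfy $\sum_iL_i^{-1/2}\le2L_0^{-1/2}$, so the parameter stays in $[a',b]$. Hence
$$\Trel(\gl,L)/L\le\max\Big\{C_0,\ \sup_{\gl'\in[a',b],\ n<L_0}\Trel(\gl',n)\Big\}<\infty .$$
This proves the theorem. \qed

\subsection{Cutoff: proof of Theorem \ref{th:cutoff}}

Let $\tau:=\tau_{d_\gl}(f_0)$. Under $\pi$ the rescaled profile tends to zero, by Lemma \ref{renewal}(iii). For $t<\tau$, $u_L(\cdot,t)$ has a non-zero limit. So the distance to equilibrium tends to $1$.

Let now $\tau<t'<t$. By Theorem \ref{th:main},
\begin{equation}\label{flat}
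\sup_{s\in[t',t]}\|u_L(\cdot,s)\|_\infty\longrightarrow0\quad\text{in probability}.
\end{equation}
By \eqref{entropy} there is $s_L\in[t',t]$ such that $\varphi:=\varphi_{L,s_L}$ satisfies $L\cE(\varphi)\le K/(t-t')$. Lemma \ref{marks} and Theorem \ref{th:gap} give, for every $\gep>0$,
$$\limsup_{L\to\infty}\Var_\pi(\varphi)\le2C\gep K/(t-t').$$
So $\Var_\pi(\varphi)\to0$. As $\varphi\ge0$ and $\pi(\varphi^2)=1$, this means that $\pi(\varphi)\to1$. Consequently
$$\|\varphi^2\pi-\pi\|_{TV}=\tfrac12\pi(|\varphi^2-1|)\le\big(2-2\pi(\varphi)\big)^{1/2}\longrightarrow0.$$
The distance to equilibrium is non-increasing in time, so it tends to zero at time $L^2t$ as well.

By Lemma \ref{tent}, $\tau_{d_\gl}(\Lambda)=T_\gl$. Starting from the highest path thus gives $\liminf\Tmix(\gep)/L^2\ge T_\gl$. For $T_\gl<t'<t$, monotonicity shows that \eqref{flat} holds for \emph{every} sequence of initial conditions. The argument above used nothing else about the initial condition, so it applies to the worst one. Hence $\limsup\Tmix(\gep)/L^2\le T_\gl$. \qed

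\appendix

\section{Proof of Proposition \ref{several}}

\subsection*{The first sequence}
Start from the largest path below $Lf_0(\cdot/L)+1$. On $LJ$ it takes only the values $0$ and $1$, so it lies below every other path there. Let $x_-<x_+$ be the extreme sites of $LJ$, and fix a small $\delta>0$.

By \eqref{holder} there is $t_0>0$ such that w.h.p.\ $\eta_{x_\pm}\le\delta L$ up to time $L^2t_0$. Choose heights $h_\pm\in[\delta L,\delta L+2]$ of the right parity. Then w.h.p., up to that time, $\eta$ lies below the stationary dynamics on $[x_-,x_+]$ with boundary values $h_\pm$.

The law of this stationary dynamics at a given time is the pinning measure on $[x_--h_-,x_++h_+]$, conditioned on the first $h_-$ steps going up and the last $h_+$ going down. Let $2n$ be the length of this interval. Consider the paths which begin and end with triangular excursions of heights $h_-$ and $h_+$. They show that the conditioning event has probability at least $Z_{n-h_--h_+}/Z_n$. By Lemma \ref{renewal}(i), this is at least $ce^{-C\delta L}$.

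By Lemma \ref{renewal}(iii), the conditional probability of having no contact in $LJ'$ is therefore at most $Ce^{C\delta L-c|J'|L}$. This tends to zero if $\delta$ is small enough.

\subsection*{The second sequence}
For $\gep\in(0,1)$ the function $\max(f_0,\gep\Lambda)$ is a droplet. Let $v^\gep$ be the solution with slope $d_\gl$ and this datum. Choose $x_1$ to the left of $J$ and $x_2$ to the right, with $f_0(x_i)\ge2c>0$.

The bound \eqref{holder} applies to $v^\gep$, by Theorem \ref{th:main}. So there is $t_0>0$, independent of $\gep$, such that $v^\gep(x_i,t)\ge c$ for $t\le t_0$. As $v^\gep(\cdot,t)$ is a droplet, $v^\gep$ is positive on $[x_1,x_2]\times[0,t_0]$ and solves the heat equation there. It therefore dominates the solution with initial value $0$ and boundary value $c$. The latter is positive for $t>0$ and does not depend on $\gep$.

Finally, let the initial path approximate $\max(f_0,\gep_L\Lambda)$, where $\gep_L\to0$. If $\gep_L$ decreases slowly enough, Theorem \ref{th:main} and a diagonal argument give $\sup_{t\le t_0}\|u_L(\cdot,t)-v^{\gep_L}(\cdot,t)\|_\infty\to0$ in probability. This sequence starts from $f_0$ and has the required property. \qed

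\begin{thebibliography}{99}

\bibitem{CV} L. A. Caffarelli and J. L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. \textbf{347} (1995), 411--441.

\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli, \emph{On the approach to equilibrium for a polymer with adsorption and repulsion}, Electron. J. Probab. \textbf{13} (2008), 213--258.

\bibitem{CFYZ} X. Chen, W. Feng, Y. Yin and X. Zhang, \emph{Rapid mixing of Glauber dynamics via spectral independence for all degrees}, arXiv:2105.15005.

\bibitem{CE} Y. Chen and R. Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, arXiv:2203.04163.

\bibitem{Dav} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. \textbf{109} (1987), 319--333.

\bibitem{FGK} K. Furukawa, Y. Giga and N. Kajiwara, \emph{Solutions to a one-dimensional combustion-type free boundary problem via maximal regularity}, arXiv:2608.19479.

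\bibitem{Gia} G. Giacomin, \emph{Random Polymer Models}, Imperial College Press, 2007.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. \textbf{118} (1988), 31--59.

\bibitem{Lac} H. Lacoin, \emph{The scaling limit of polymer pinning dynamics and a one dimensional Stefan freezing problem}, Comm. Math. Phys. \textbf{331} (2014), 21--66; arXiv:1204.1253.

\bibitem{LT} H. Lacoin and A. Teixeira, \emph{A mathematical perspective on metastable wetting}, arXiv:1312.7732.

\bibitem{PY} A. Petrosyan and N. K. Yip, \emph{Nonuniqueness in a free boundary problem from combustion}, J. Geom. Anal. \textbf{18} (2008).

\bibitem{Wei} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations \textbf{17} (2003).

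\bibitem{Yang} S. Yang, \emph{Cutoff for polymer pinning dynamics in the repulsive phase}, arXiv:1909.04635.

\end{thebibliography}

\end{document}
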